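\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\qqq}{\mathbb{Q}}
\newcommand{\rrr}{\mathbb{R}}
\newcommand{\ccc}{\mathbb{C}}
\newcommand{\zzz}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
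\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[A Connectedness Principle for Isotropy Groups]{A Connectedness Principle for Isotropy Groups and a Characterization of the Eschenburg Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an isometric $T^k$-action on a closed manifold of positive sectional curvature, the union of the isotropy groups is $(k-1)$-connected in the space of paths that return to the orbit of their starting point. The bound is sharp, involves no assumption on dimension or codimension, and has an analog in non-negative curvature. As the main application, we show that a closed, simply connected, positively curved $7$-manifold with $T^3$-symmetry is homeomorphic to a sphere or diffeomorphic to an Eschenburg space.
\end{abstract}
\maketitle

\section{Introduction}

The Grove Symmetry Program studies manifolds of positive or non-negative sectional curvature under the assumption that the isometry group is large. Its hope is that, as the assumption is relaxed, the classification will at some point produce more than the obvious examples.

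For torus actions in positive curvature, this point is reached just below the top. By Grove and Searle \cite{GS}, the symmetry rank of a closed, positively curved $n$-manifold is at most $\lfloor (n+1)/2\rfloor$, and in the simply connected case only spheres and complex projective spaces attain the bound. Simply connected manifolds of \emph{almost maximal} symmetry rank, one less than this, were determined up to homeomorphism by Hsiang and Kleiner \cite{HK} for $n=4$, by Rong \cite{R1} for $n=5$, and by Fang and Rong \cite{FR} for $n\geq 8$ (see also Wilking \cite{W}). All of them are rank one symmetric spaces. These results leave out dimensions $6$ and $7$, where other examples exist. In dimension $7$ there are infinitely many: the spaces of Aloff and Wallach \cite{AW} and of Eschenburg \cite{E}.

In non-negative curvature, Dong, Escher, and Searle \cite{DES} proposed to organize torus actions by the rank of the largest isotropy group. Together with \cite{ES}, their work covers the actions for which this rank is at least the cohomogeneity minus one, and it rests on fixed point sets of codimension two. The Eschenburg spaces belong to the next case: the cohomogeneity is four, the largest isotropy group has rank two, and every fixed point set has codimension at least four.

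We begin with a tool that controls the isotropy groups when no large fixed point set is present. For an action of a torus $T$ on $M$, set
$$\cL=\{(\gamma,g)\in H^1([0,1],M)\times T : \gamma(1)=g\gamma(0)\},\qquad \cI=\{(x,g)\in M\times T : gx=x\}.$$
We call the elements of $\cL$ \emph{twisted loops}. The union $\cI$ of the isotropy groups sits inside $\cL$ as the constant ones. Let $\rho(M)\geq 1$ be the largest number of linearly independent parallel Jacobi fields along a complete, non-constant geodesic of $M$. In positive curvature, $\rho(M)=1$.

\begin{theoremlet}\label{A}
Let $M$ be a closed, connected Riemannian manifold of non-negative curvature with an effective, isometric $T^k$-action. Then the inclusion $\cI\subset\cL$ is $(k-\rho(M))$-connected. In particular, it is $(k-1)$-connected if $M$ is positively curved.
\end{theoremlet}

We use Theorem \ref{A} through the following consequence in equivariant cohomology.

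\begin{theoremlet}\label{B}
In the setting of Theorem \ref{A}, suppose that $M$ is simply connected. Let $u_1,\dots,u_r\in H^2_T(M;\qqq)$ be linearly independent, where $r\leq k-\rho(M)$. Then there is an orbit on which the restrictions of $u_1,\dots,u_r$ are still linearly independent.
\end{theoremlet}

For classes coming from $H^2(BT;\qqq)$, Theorem \ref{B} produces an orbit of dimension at most $\rho(M)$. In positive curvature, this is the classical theorem of Berger \cite{Be} and Sugahara \cite{Su} that some orbit is a point or a circle; see Mouill\'e \cite{Mo} for a version in intermediate Ricci curvature. The standard $T^k$-action on $S^{2k-1}$ has no fixed point, so Theorems \ref{A} and \ref{B} are both sharp. The new information comes from the classes that restrict non-trivially to $H^2(M;\qqq)$. A first application holds in every dimension.

\begin{theoremlet}\label{C}
Let $M^n$ be closed, simply connected, and positively curved. Suppose that $H^2(M;\qqq)$ is spanned by one non-zero class whose square vanishes. Then the symmetry rank of $M$ is at most $2$ if $n$ is even, and at most $3$ if $n$ is odd.
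\end{theoremlet}

This applies to $S^2\times N$ for every closed, simply connected $N$ with $b_2(N)=0$. The bound in odd dimensions is attained by the Eschenburg spaces. Here an \emph{Eschenburg space} is the quotient of $SU(3)$ by a free circle action of the form
$$z\cdot U=\diag(z^{p_1},z^{p_2},z^{p_3})\,U\,\diag(z^{q_1},z^{q_2},z^{q_3})^{-1},\qquad \textstyle\sum p_l=\sum q_l.$$
Multiplication by diagonal matrices on both sides induces a $T^3$-action on it. Our main result says that these spaces are characterized by curvature and symmetry.

\begin{theoremlet}\label{D}
Let $M^7$ be a closed, simply connected, positively curved Riemannian manifold with an effective, isometric $T^3$-action. Then one of the following holds:
\begin{enumerate}
\item $M$ is homeomorphic to $S^7$; or
\item $M$ is diffeomorphic, and equivariantly homeomorphic, to an Eschenburg space.
\end{enumerate}
\end{theoremlet}

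In particular, $b_2(M)\leq 1$ and $M$ is rationally elliptic, as the Bott Conjecture predicts. Theorem \ref{D} also separates positive from non-negative curvature more finely than rational homotopy does. The quotients $(S^3\times S^5)/S^1$ by free linear actions appear in the classifications of \cite{ES,DES} and have the rational homotopy type of the Eschenburg spaces. They have $\pi_4\cong\zzz_2$, whereas $\pi_4(SU(3))=0$, so none of them admits a positively curved metric with $T^3$-symmetry.

\begin{remark}
Theorem \ref{D} does not decide whether a $T^3$-invariant metric of positive curvature exists on an Eschenburg space other than those found in \cite{E}, or on an exotic sphere. Nor do we settle dimension $6$. There the torus has rank two, Theorem \ref{B} applies to only one class at a time, and our proof needs two.
\end{remark}

Theorem \ref{A} is modeled on the connectedness theorems of Wilking \cite{W} and of Fang, Mendon\c{c}a, and Rong \cite{FMR}, with the rank of the torus in place of the expected dimension of an intersection. The Morse theory of paths twisted by a fixed isometry is due to Grove \cite{G}. On the level of $\pi_0$, the theorem is close to the result of Rong \cite{R2} that an isometry commuting with the torus preserves a circle orbit. It differs in kind from the dimension-free results of Kennard, Wiemeler, and Wilking \cite{KWW} and of Nienhaus and Wulle \cite{NW}, which start from the cohomology of fixed point components.

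The proof is an index estimate with two ingredients. First, Synge's parallel fields are replaced by \emph{primitives of Killing fields}, which supply one negative direction for each dimension of the orbits that a geodesic meets. Second, the directions lost to isotropy are recovered by perturbing the energy with a function of the holonomy.

\subsection{Organization} Section \ref{s2} collects background material and describes the actions of cohomogeneity four that arise. Section \ref{s3} contains the index estimate. We deduce Theorem \ref{A} in Section \ref{s4}, and Theorems \ref{B}, \ref{C}, and \ref{D} in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Transformation Groups} Throughout, $T$ is a torus with Lie algebra $\ft$, acting smoothly and effectively on a closed, connected manifold $M$. We write $T_x$ for the isotropy group at $x$, and $K_c$ for the action field of $c\in\ft$. We refer to \cite{Br} for the Slice Theorem and for the fact that $M/T$ is simply connected if $M$ is.

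The equivariant cohomology of the orbit through $x$ is $H^*(BT_x)$, which is a polynomial ring over $\qqq$. By Hattori and Yoshida \cite{HY}, $H^2_T(M;\zzz)$ classifies the equivariant complex line bundles over $M$. The class of such a bundle restricts on the orbit of $x$ to the character of $T_x$ on the fiber over $x$. If $M$ is simply connected, there is an exact sequence
\begin{equation}\label{H2}
0\to H^2(BT)\to H^2_T(M)\to H^2(M)\to 0 .
\end{equation}

\begin{lemma}\label{ENR}
The space $\cI$ is compact and locally contractible. Hence, whenever $\cI$ is embedded in a manifold, some neighborhood of $\cI$ can be deformed into $\cI$, within the manifold and relative to $\cI$.
\end{lemma}

\begin{proof}
Let $(x,g)\in\cI$, let $H=T_x$, and let $S$ be the slice representation. Near $(x,g)$, the space $\cI$ is the product of a ball in $T/H$ with a neighborhood of the origin in $\{(v,c)\in S\times\fh : g\exp(c)v=v\}$. Diagonalizing $H$ on $S\otimes\ccc$ shows that, for small $c$, this condition is equivalent to $gv=v$ and $c\cdot v=0$. These equations define a cone. A compact, locally contractible subset of a manifold is a neighborhood retract \cite[Theorem A.7]{H}, and near $\cI$ the retraction is homotopic to the inclusion along short geodesics.
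\end{proof}

\subsection{Torus Actions of Cohomogeneity Four}\label{s2.2} The following actions have complexity one and are in general position, in the terminology of Ayzenberg \cite{Ay}, who described the local structure of such orbit spaces.

\begin{definition}[{\bf Trivalent Action}]
An action of $T=T^{n-4}$ on a simply connected $M^n$ is \emph{trivalent} if every non-trivial isotropy group $H$, with its slice representation, is of one of the following types:
\begin{enumerate}
\item $H=\{(t_1,t_2)\in T^2: t_1t_2=1\}$ acts on $\ccc^2\oplus\rrr$, trivially on $\rrr$; or
\item $H=\{(t_1,t_2,t_3)\in T^3: t_1t_2t_3=1\}$ acts on $\ccc^3$.
\end{enumerate}
We also require that the closure of each component of the set of orbits of the first type contain an orbit of the second type.
\end{definition}

The invariant maps
$$(|z_1|^2-|z_2|^2,\ z_1z_2,\ y)\qquad\text{and}\qquad(|z_1|^2-|z_3|^2,\ |z_2|^2-|z_3|^2,\ z_1z_2z_3)$$
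identify the quotients of these two slices with $\rrr^4$. Thus $X=M/T$ is a closed, simply connected topological $4$-manifold, which we orient. The non-free orbits form a finite trivalent graph $\cG\subset X$, whose vertices are the orbits of the second type. Each edge $e$ has an isotropy circle $C_e$. The three circles at a vertex are distinct, so no edge joins a vertex to itself.

Let $X_0=X\setminus\cG$, and let $M_0\to X_0$ be the principal $T$-bundle of free orbits. Since $M\setminus M_0$ is a union of submanifolds of codimension four, the inclusion $M_0\subset M$ is $3$-connected. So $X_0$ is simply connected, $H^2_T(M)=H^2(X_0)$, and the homotopy sequence of the bundle reads
\begin{equation}\label{beta}
0\to\pi_2(M)\to H_2(X_0)\xrightarrow{\ \beta\ }\pi_1(T)\to0 .
\end{equation}
An oriented edge $e$ has an oriented linking sphere $S_e\subset X_0$. We call $w(e)=\beta[S_e]$ the \emph{label} of $e$. It generates $\pi_1(C_e)$, and any two of the labels at a vertex form a basis of the fundamental group of the isotropy group there. Alexander duality gives exact sequences
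\begin{align}
&0\to H^1(\cG)\to H_2(X_0)\to H_2(X)\to0,\label{hom}\\
&0\to H^2(X)\to H^2_T(M)\xrightarrow{\ \delta\ }H_1(\cG)\to0.\label{cohom}
\end{align}
In \eqref{hom}, the cochain dual to $e$ maps to $[S_e]$. In \eqref{cohom}, $\delta u=\sum_e u[S_e]\,e$.

\begin{lemma}\label{support}
A class $u\in H^2_T(M;\qqq)$ restricts to zero on every orbit outside the closed support of the cycle $\delta u$.
\end{lemma}

\begin{proof}
This is clear for free orbits. The map $S_e=S^3/C_e\to BC_e$ induces an isomorphism on $H^2$, so the restriction of $u$ to an orbit in $e$ is $\pm u[S_e]$. At a vertex, the three circles generate the isotropy group, so the restriction vanishes if all three coefficients do.
\end{proof}

\begin{example}\label{models}
The maximal torus of $SU(4)$ acts trivalently on $S^7$, with graph $K_4$.

Next, consider pairs $(A,B)$ of diagonal matrices in $U(3)$ with $\det A=\det B$, modulo the pairs $(zI,zI)$. They form a $4$-torus, which acts on $SU(3)$ by $U\mapsto AUB^{-1}$. A pair fixes $U$ exactly when $A_{ll}=B_{mm}$ whenever $U_{lm}\neq0$. Hence the action is free off the nine submanifolds $\{|U_{lm}|=1\}$. On them the isotropy group is a circle with normal weights $\pm1$, except along the six orbits of monomial matrices. At the identity, the slice has characters $A_{11}/A_{22}$, $A_{22}/A_{33}$, $A_{33}/A_{11}$, and the other five orbits are similar. So the action is trivalent. Its vertices are the permutations of three letters, and the edge $(l,m)$ joins the even and the odd permutation taking $l$ to $m$. The graph is therefore $K_{3,3}$.

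Both $S^7$ and $SU(3)$ are $2$-connected, and in both cases the rank of the torus equals $b_1(\cG)$. By \eqref{beta} and \eqref{hom}, both orbit spaces are homotopy $4$-spheres, and in both cases $\beta$ identifies $H^1(\cG)$ with the fundamental group of the torus.
\end{example}

These two graphs are singled out by a special case of a theorem of Lov\'asz \cite{L}. We include the short proof.

\begin{lemma}\label{graph}
Let $\cG$ be a finite trivalent graph, possibly with multiple edges but without loops. If $b_1(\cG)\geq3$ and any two circuits of $\cG$ intersect, then $\cG$ is $K_4$ or $K_{3,3}$.
\end{lemma}

\begin{proof}
Every component contains a circuit, so $\cG$ is connected. If it has $v$ vertices, then $b_1=v/2+1$, and so $v\geq4$. A shortest circuit, of length $l$, has no chord, so exactly one edge leaves it at each of its vertices. The other vertices span a non-empty forest with $3v/2-2l$ edges. Hence $3v/2-2l\leq v-l-1$, that is, $v\leq 2l-2$. In particular $l\geq3$. Some vertex of the forest is joined to two vertices of the circuit, which gives $l\leq 2+l/2$. If $l=3$, then $v=4$ and $\cG=K_4$. If $l=4$, then $v=6$ and $\cG$ has no triangle, so $\cG=K_{3,3}$.
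\end{proof}

\subsection{Geometric results in positive curvature} We use two known results. The second follows from Theorem 2.1 and Lemma 2.2 of \cite{W} and the Poincar\'e Conjecture.

\begin{theorem}\cite{Be,Su}\label{berger}
An isometric torus action on a closed, positively curved manifold has a fixed point if the dimension is even, and an orbit of dimension at most one if the dimension is odd.
\end{theorem}

\begin{theorem}\cite{W}\label{wilking}
A closed, simply connected, positively curved $7$-manifold that contains a closed, embedded, totally geodesic submanifold of codimension two is homeomorphic to $S^7$.
\end{theorem}

\section{The Index of Twisted Loops}\label{s3}

In this section, $M^n$ and $T=T^k$ are as in Theorem \ref{A}, and $\rho=\rho(M)$. We fix an inner product on $\ft$. A continuous, piecewise smooth vector field $V$ along a twisted loop $(\gamma,g)$ is \emph{periodic} if $V(1)=g_*V(0)$. Since $T$ is abelian, each $K_c$ is periodic along $\gamma$. We write $V'$ for the covariant derivative, $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm on $[0,1]$, and
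$$R_\gamma(V)=\int_0^1\langle R(V,\dot\gamma)\dot\gamma,V\rangle\,dt\geq0,\qquad E(\gamma)=\tfrac12\|\dot\gamma\|^2 .$$

We work with broken geodesics. Fix $b>0$ and an integer $N$ such that $\sqrt{2b/N}$ is less than the injectivity radius of $M$. For $(x_0,\dots,x_{N-1},g)\in M^N\times T$, put $x_N=gx_0$ and $E=\frac N2\sum_{l=1}^N d(x_{l-1},x_l)^2$. Let $B$ be the open set where $E<b$. We regard a point of $B$ as the twisted loop $(\gamma,g)$ with $\gamma(l/N)=x_l$ that is a minimal geodesic between consecutive points. The function $E$ is smooth on $B$, the sets $B^a=\{E\leq a\}$ with $a<b$ are compact, and $B^0=\cI$. By the first variation formula, at a critical point of $E$ the curve $\gamma$ is a geodesic perpendicular to the orbits, and $\dot\gamma$ is periodic. It then extends to a complete geodesic with $\gamma(t+1)=g\gamma(t)$.

Fix $0<a<a'<b$. At a critical point with $a\leq E\leq a'$, consider the quadratic form
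$$q(V)=\|V'\|^2+R_\gamma(V)$$
on periodic fields. It is non-negative, and its kernel consists of parallel Jacobi fields. Hence its $(\rho+1)$-st eigenvalue with respect to $\|\cdot\|^2$ is positive. These critical points form a compact set, on which that eigenvalue is continuous, so it is bounded below by some $\lambda>0$. Choose $\eta\in(0,\pi)$ with
\begin{equation}\label{eta}
2\eta^2<\lambda .
\end{equation}

Choose a trigonometric polynomial $f(\theta)=\sum_{l\geq1}a_l\cos l\theta$ with $f''<0$ on $[\eta,2\pi-\eta]$. For instance, let $f''+1$ be a Fej\'er kernel of high order. The \emph{holonomy} of $(\gamma,g)\in B$ is the orthogonal transformation $O=P_1^{-1}\circ g_*$ of $T_{\gamma(0)}M$, where $P_t$ is parallel transport along $\gamma|_{[0,t]}$. Define a smooth function on $B$ by
$$\phi=\sum_l a_l\tr(O^l).$$
Equivalently, $\phi$ is the sum of $f(\theta)$ over the eigenvalues $e^{i\theta}$ of $O$.

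\begin{theorem}\label{index}
For all sufficiently small $\epsilon>0$, every critical point of $E+\epsilon\phi$ in $\{a\leq E\leq a'\}$ has index at least $k-\rho+1$.
\end{theorem}

The proof takes four steps. We first compute a second variation, then construct a space of test variations, then estimate the Killing fields that enter them, and finally show that the Hessian is negative definite on that space.

\subsection{Step 1 of the Proof of Theorem \ref{index}}
The next formula does not require $\gamma$ to be a geodesic.

\begin{lemma}\label{second}
Let $(\gamma,g)$ be a piecewise smooth twisted loop, $V$ a periodic field, and $c\in\ft$. Define twisted loops by
\begin{equation}\label{variation}
\gamma_s(t)=\exp(-2stc)\cdot\exp_{\gamma(t)}(sV(t)),\qquad g_s=\exp(-2sc)\,g .
\end{equation}
If $V'=K_c+e$ along $\gamma$, then
$$\frac{d^2}{ds^2}\Big|_{s=0}E(\gamma_s)=-3\|K_c\|^2-6(K_c,e)+\|e\|^2-R_\gamma(V).$$
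\end{lemma}

\begin{proof}
Put $\sigma_s=\exp_\gamma(sV)$. Since $T$ acts isometrically, $|\dot\gamma_s|=|\dot\sigma_s-2sK_c\circ\sigma_s|$. Hence
$$E(\gamma_s)=E(\sigma_s)-2s\mu(s)+2s^2\|K_c\circ\sigma_s\|^2,\qquad\text{where }\ \mu(s)=(\dot\sigma_s,K_c\circ\sigma_s).$$
The curves $s\mapsto\sigma_s(t)$ are geodesics, so the second derivative of $E(\sigma_s)$ at $0$ is $\|V'\|^2-R_\gamma(V)$. The operator $\nabla K_c$ is skew-symmetric and $\langle V,K_c\rangle$ takes the same value at $0$ and $1$. Therefore
$$\mu'(0)=(V',K_c)+(\dot\gamma,\nabla_VK_c)=(V',K_c)-(V,K_c')=2(V',K_c).$$
The second derivative of $E(\gamma_s)$ at $0$ is thus $\|V'\|^2-R_\gamma(V)-8(V',K_c)+4\|K_c\|^2$. Now substitute $V'=K_c+e$.
\end{proof}

\subsection{Step 2 of the Proof of Theorem \ref{index}}
Suppose that the theorem fails. Then there are positive numbers $\epsilon_j\to0$ and critical points $z_j=(\gamma_j,g_j)$ of $E+\epsilon_j\phi$, each of index at most $k-\rho$, that converge to a critical point $z=(\gamma,g)$ of $E$ with $a\leq E(z)\leq a'$. We identify $T_{\gamma_j(t)}M$ with $T_{\gamma(t)}M$ by parallel transport along the short geodesic between the two points. In what follows, $C$ and $\kappa$ denote positive constants that do not depend on $j$.

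Let $H\subset T$ be the largest subtorus that fixes $\gamma$ pointwise. Its Lie algebra is $\fh=\{c:K_c\circ\gamma=0\}$. Let $F$ be the component of the fixed point set of $H$ that contains $\gamma$. It is $T$-invariant and totally geodesic, and
$$TM|_F=TF\oplus\bigoplus_\alpha\nu_\alpha ,$$
where $\nu_\alpha$ is a complex bundle on which $c\in\fh$ acts by $i\alpha(c)$. This splitting and the complex structures are parallel and $T$-invariant. So the holonomy $O$ of $z$ preserves the splitting and is unitary on each $\nu_\alpha$. The weights $\alpha$ span $\fh^*$, because the action is effective.

Call $\alpha$ \emph{resonant} if $O$ has an eigenvalue $e^{i\theta}$ on $\nu_\alpha$ with $|\theta|\leq\eta$. Let $W$ be the sum of the $\nu_\alpha$ with $\alpha$ resonant, and $W'$ the sum of the others. Let $\fh_0\subset\fh$ be the common kernel of the resonant weights. Choose a complement $\fm$ of $\fh$ in $\ft$, and put
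$$\ft_0=\fh_0\oplus\fm .$$

Give $B\subset M^N\times T$ the product metric, and view $c\in\ft$ as a vector tangent to the last factor. If $c\in\fh$, then replacing $g$ by $\exp(sc)g$ leaves $\gamma$ unchanged and multiplies $O$ on $\nu_\alpha$ by $e^{is\alpha(c)}$. For $c\in\fh_0$ we obtain
\begin{equation}\label{concave}
\Hess_z\phi(c,c)=2\sum_{\alpha\text{ not resonant}}\ \sum_{\theta}f''(\theta)\,\alpha(c)^2\leq-\kappa|c|^2 ,
\end{equation}
where $e^{i\theta}$ runs over the complex eigenvalues of $O$ on $\nu_\alpha$.

The resonant weights compensate for the passage from $\ft$ to $\ft_0$. The periodic sections of $W$ along $\gamma$ have an $L^2$-orthogonal basis of fields $e^{i\theta t}P_tw$, with $\theta\in\rrr$ and $Ow=e^{i\theta}w$. On such a field the covariant derivative is multiplication by $i\theta$. Let $\cE$ be the complex span of those with $|\theta|\leq\eta$. Each resonant weight contributes to $\cE$, so in real dimensions
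\begin{equation}\label{count}
\dim\ft_0+\dim\cE\geq k .
\end{equation}
Expanding in this basis also gives
\begin{equation}\label{slow}
\|U'\|\leq\eta\|U\|\qquad\text{for every periodic section $U$ of $W$ with $U'\in\cE$.}
\end{equation}

Let $Y_1,\dots,Y_\rho$ be eigenfields for the first $\rho$ eigenvalues of $q$ along $\gamma$. Define $\cP_j$ to be the vector space of triples $(V,c,e)$, where $V$ is a periodic field along $(\gamma_j,g_j)$, $c\in\ft_0$, $e\in\cE\oplus\rrr\dot\gamma$, and
$$V'=K_c\circ\gamma_j+e,\qquad (V,Y_1)=\dots=(V,Y_\rho)=0 .$$
The differential equation has a unique solution for each choice of $V(0)$, $c$, and $e$. Periodicity imposes $n$ linear conditions, and orthogonality imposes $\rho$. By \eqref{count},
\begin{equation}\label{dimP}
\dim\cP_j\geq n+(k+1)-n-\rho=k-\rho+1 .
\end{equation}

\subsection{Step 3 of the Proof of Theorem \ref{index}}
For $c\in\fh_0$, the fields $K_c\circ\gamma_j$ tend to zero, so we need estimates relative to their own size.

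\begin{lemma}\label{killing}
For large $j$ and all $c=c_0+c_1\in\fh_0\oplus\fm$, the field $J=K_c\circ\gamma_j$ has the following properties:
\begin{enumerate}
\item $|c_1|\leq C\|J\|$;
\item The component of $J$ in $W\oplus\rrr\dot\gamma$ has norm at most $o(1)\|J\|$, where $o(1)\to0$ as $j\to\infty$, uniformly in $c$; and
\item $\sup|J|+\sup|J'|\leq C\|J\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma_j(t)=\exp_y(v)$, with $y\in F$ and $v$ normal to $F$. Then $y\to\gamma(t)$ and $v\to0$, uniformly in $t$. We have
$$K_{c_0}(\gamma_j(t))=(d\exp_y)_v(c_0\cdot v),\qquad c_0\cdot v\in W'_y .$$
So the component of $K_{c_0}\circ\gamma_j$ perpendicular to $W'$ is pointwise at most $o(1)|K_{c_0}\circ\gamma_j|$. On the other hand, $K_{c_1}\circ\gamma_j$ differs from $K_{c_1}\circ\gamma$ by at most $o(1)|c_1|$. The latter field is tangent to $F$, is perpendicular to $\dot\gamma$, and has norm at least $\kappa|c_1|$. Since $TF\perp W'$, it follows that
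$$\|K_{c_0}\circ\gamma_j\|+|c_1|\leq C\|J\| .$$
This proves Parts 1 and 2.

On each of the $N$ geodesic segments of $\gamma_j$, the field $J$ solves the Jacobi equation. The coefficients of this equation are bounded independently of $j$, so the $C^1$-norm of a solution is bounded by a fixed multiple of its $L^2$-norm. This is Part 3.
\end{proof}

\subsection{Step 4 of the Proof of Theorem \ref{index}}
Given $(V,c,e)\in\cP_j$, apply the variation \eqref{variation} to $(\gamma_j,g_j)$ and evaluate at the times $l/N$. This gives a curve $z_j(s)$ in $B$ through $z_j$, whose initial velocity depends linearly on $(V,c,e)$. Let $E''$ and $\phi''$ be the second derivatives of $E$ and $\phi$ along this curve at $s=0$, and put
$$J=K_c\circ\gamma_j,\qquad m=|V(0)|+\|J\|+\|e\| .$$
Note that $\sup|V|+\sup|J|\leq Cm$, by Lemma \ref{killing}.

\begin{lemma}\label{energy}
For large $j$, we have $E''\leq-\kappa m^2$ on $\cP_j$.
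\end{lemma}

\begin{proof}
The energy of $z_j(s)$ is at most that of the varied curve in \eqref{variation}, with equality at $s=0$. By Lemma \ref{second},
\begin{equation}\label{upper}
E''\leq-3\|J\|^2-6(J,e)+\|e\|^2-R_{\gamma_j}(V).
\end{equation}
This settles the case $m=0$. If the lemma is false, then along a subsequence there are triples with $m=1$ for which the right-hand side of \eqref{upper} has a non-negative limit. By Part 3 of Lemma \ref{killing}, we may assume that $J$, $e$, and $V$ converge uniformly to fields along $\gamma$, which we denote by the same letters. The limit $V$ is periodic, is $L^2$-orthogonal to $Y_1,\dots,Y_\rho$, and satisfies
$$V'=J+e,\qquad |V(0)|+\|J\|+\|e\|=1 .$$
By Part 2 of Lemma \ref{killing}, $J$ is pointwise perpendicular to $W\oplus\rrr\dot\gamma$. In particular $J\perp e$, and so $V\neq0$.

The function $\langle V,\dot\gamma\rangle$ is periodic and has constant derivative $\langle e,\dot\gamma\rangle$. This constant must vanish, so $e\in\cE$. The $W$-component of $V$ has derivative $e$, so $\|e\|\leq\eta\|V\|$ by \eqref{slow}. Moreover, $q(V)\geq\lambda\|V\|^2$. The limit of the right-hand side of \eqref{upper} is therefore
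$$-3\|J\|^2+\|e\|^2-R_\gamma(V)=-2\|J\|^2+2\|e\|^2-q(V)\leq(2\eta^2-\lambda)\|V\|^2 .$$
This is negative by \eqref{eta}, a contradiction.
\end{proof}

\begin{lemma}\label{phi}
For large $j$, we have $\phi''\leq-\kappa|c|^2+Cm^2$ on $\cP_j$.
\end{lemma}

\begin{proof}
The $T$-component of $z_j(s)$ is a geodesic with velocity $-2c$. Its component at time $t=l/N$ has initial velocity $V-2tK_c$ and initial acceleration $-4t\nabla_VK_c+4t^2\nabla_{K_c}K_c$. Since $|\nabla K_c|\leq C|c|$, these are bounded by $Cm$ and $C|c|m$, respectively. Hence
$$\phi''\leq4\Hess_{z_j}\phi(c,c)+C(|c|m+m^2).$$
Write $c=c_0+c_1$. By \eqref{concave} and continuity, $\Hess_{z_j}\phi(c_0,c_0)\leq-\frac\kappa2|c_0|^2$ for large $j$. By Lemma \ref{killing}, $|c_1|\leq Cm$. The lemma follows by absorbing the terms in $|c|m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
By Lemmas \ref{energy} and \ref{phi},
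$$E''+\epsilon_j\phi''\leq-(\kappa-C\epsilon_j)m^2-\epsilon_j\kappa|c|^2 .$$
For large $j$, this is negative for every non-zero triple in $\cP_j$. Since $z_j$ is a critical point of $E+\epsilon_j\phi$, the left-hand side is the Hessian of that function evaluated on the initial velocity of $z_j(s)$. So these velocities form a subspace of dimension $\dim\cP_j$ on which the Hessian is negative definite. By \eqref{dimP}, this contradicts the choice of $z_j$.
\end{proof}

\section{The Proof of Theorem \ref{A}}\label{s4}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\psi:(D^r,\partial D^r)\to(\cL,\cI)$ be a map, with $r\leq k-\rho(M)$. We must deform it into $\cI$ relative to $\partial D^r$.

As in \cite[\S16]{Mi}, we first replace the paths by broken geodesics with the same endpoints, which does not move the constant paths. For suitable $b$ and $N$, we may then assume that $\psi$ maps into $B$. Choose a regular value $a'<b$ of $E$ such that the image of $\psi$ lies in $B^{a'}$. The compact sets $B^a$ shrink to $\cI$ as $a\to0$. By Lemma \ref{ENR} and Sard's theorem, there is a regular value $a\in(0,a')$ such that $B^a$ can be deformed into $\cI$, within $B$ and relative to $\cI$.

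Let $\phi$ be the function of Section \ref{s3} for these $a$ and $a'$. Let $\chi$ be a smooth function with compact support in $(a,a')$ that equals $1$ near the critical values of $E$ in that interval. For small $\epsilon>0$, the function $E+\epsilon\chi(E)\phi$ has the same sublevel sets as $E$ at $a$ and $a'$. Its critical points between these levels lie in the open set where $\chi(E)$ is identically $1$, so they have index at least $k-\rho(M)+1$ by Theorem \ref{index}.

A $C^2$-small perturbation makes these critical points non-degenerate and preserves the lower bound on the index \cite[\S22]{Mi}. Thus $B^{a'}$ is obtained from $B^a$, up to homotopy, by attaching cells of dimension greater than $r$. It follows that $\psi$ can be deformed into $B^a$, and then into $\cI$, relative to $\partial D^r$.
\end{proof}

\section{The Proofs of Theorems \ref{B}, \ref{C}, and \ref{D}}\label{s5}

\begin{proof}[{\bf Proof of Theorem \ref{B}}]
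After rescaling, the $u_l$ are the classes of equivariant Hermitian line bundles $L_l$. Choose invariant unitary connections on them. For such a bundle $L$, define $h_L:\cL\to S^1$ by
$$g\cdot v=h_L(\gamma,g)\,P_1v,\qquad v\in L_{\gamma(0)},$$
where $P_1$ is parallel transport along $\gamma$. The homotopy class of $h_L$ does not depend on the connection. Put $h=(h_{L_1},\dots,h_{L_r}):\cL\to T^r$. Fix $p\in M$, and let $\cL_p\subset\cL$ consist of the twisted loops that start at $p$.

We claim that $h_*\pi_1(\cL_p)$ has finite index in $\zzz^r$. If not, then $h_L$ is trivial on $\pi_1(\cL_p)$ for some $L=\bigotimes L_l^{n_l}$ with $(n_1,\dots,n_r)\neq0$. On the subspace of loops with $g=1$, the map induced by $h_L$ is, up to sign, the evaluation of $c_1(L)$ on $\pi_2(M)=H_2(M)$. So $c_1(L)=0$. By \eqref{H2}, $L$ is the trivial bundle with $T$ acting through a character $\xi$, and $h_L$ is homotopic to $(\gamma,g)\mapsto\xi(g)$. The projection $\cL_p\to T$ is a fibration with connected fiber $\Omega M$, so it is onto on $\pi_1$. Thus $\xi$ is trivial and $\sum n_lu_l=0$, a contradiction.

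The space $\cL_p$ has the product $(\gamma,g)(\gamma',g')=(\gamma*g\gamma',gg')$, and $h$ is multiplicative. Choose $r$ loops in $\cL_p$ whose images in $\zzz^r$ are linearly independent. Their product is a map $\psi:T^r\to\cL$ such that $h\circ\psi$ has non-zero degree. By Theorem \ref{A}, $\psi$ is homotopic to a map into $\cI$. Hence $h(\cI)=T^r$.

On $\{x\}\times T_x\subset\cI$, the map $h$ is the homomorphism given by the characters of $T_x$ on the fibers of $L_1,\dots,L_r$. So $T^r$ is the union of the closed subgroups $h(\{x\}\times T_x)$. A torus has only countably many proper closed subgroups, and each has measure zero. Therefore $h(\{x\}\times T_x)=T^r$ for some $x$. At this point the $r$ characters are linearly independent over $\qqq$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{C}}]
Suppose that the bound fails. By Theorem \ref{berger}, some $3$-torus $T$ acts effectively and isometrically with a fixed point $p$. We use rational coefficients. By \eqref{H2}, the generator of $H^2(M)$ lifts to a class $u\in H^2_T(M)$ that vanishes at $p$. Since $u^2$ restricts to zero in $H^4(M)$, the Serre spectral sequence of the Borel fibration gives
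$$u^2=\xi u+\zeta,\qquad \xi\in H^2(BT),\quad \zeta\in H^4(BT).$$
Restricting to $p$ shows that $\zeta=0$, so $u(u-\xi)=0$. Both factors are non-zero. Apply Theorem \ref{B} to a basis of their span. We obtain an orbit on which both factors are non-zero, which is impossible because $H^*(BT_x)$ is a polynomial ring.
\end{proof}

For Theorem \ref{D}, we first reduce to trivalent actions, and then show that these are determined by their labeled graphs.

\begin{lemma}\label{reduction}
Let $M$ and $T=T^3$ be as in Theorem \ref{D}. Then $M$ is homeomorphic to $S^7$, or the action is trivalent.
\end{lemma}

\begin{proof}
Fixed point components of elements of $T$ are totally geodesic and of even codimension. By Theorem \ref{wilking}, we may assume that they have codimension at least four for every non-trivial element. Let $H\neq1$ be an isotropy group, of dimension $s$. It acts faithfully on the slice, which has dimension $4+s$, and preserves its orientation.

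If $s=0$, then a non-trivial element of $H$ fixes only the origin of the slice. The orbit is then a totally geodesic flat torus, which is impossible.

So $s\geq1$, and the slice is $\ccc^m\oplus\rrr^{4+s-2m}$, where the identity component of $H$ has non-zero weights on $\ccc^m$ and acts trivially on the second summand. The common kernel of $s-1$ independent weights contains a circle, which must move at least two complex coordinates. Hence $m\geq s+1$, and so $(s,m)$ is $(1,2)$ or $(2,3)$. Being abelian, $H$ acts diagonally on $\ccc^m$ in suitable coordinates. When $s=1$, it acts trivially on the remaining line, since it preserves orientation. Thus $H$ is a closed subgroup of codimension one in $T^m$, that is, the kernel of a character $t_1^{n_1}\cdots t_m^{n_m}$. It meets each coordinate circle trivially, so each $n_l=\pm1$. After conjugating some coordinates, the slice has the required form.

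Finally, a component of the set of orbits with circle isotropy lies in a closed, totally geodesic $3$-manifold, which has finite fundamental group. The quotient of this $3$-manifold by $T$ is therefore an interval and not a circle. Its endpoints are orbits of the second type.
\end{proof}

\begin{proposition}\label{rigidity}
Let $M^7$ and $M'^{\,7}$ carry trivalent $T^3$-actions whose orbit spaces $X$ and $X'$ are oriented homotopy $4$-spheres. Suppose that their graphs are connected and that there is an isomorphism between them that preserves labels. Then $M$ and $M'$ are equivariantly homeomorphic and diffeomorphic.
\end{proposition}

\begin{proof}
The non-free orbits of $M$ have a closed, invariant neighborhood $U$ made of a tube $T\times_HD^6$ for each vertex and a thin tube $(T\times_{C_e}D^4)\times[0,1]$ for each edge. We round the corners, and define $U'\subset M'$ in the same way. The labels at a vertex determine $H$, its slice representation, and the axis that belongs to each edge. So corresponding vertex tubes are equivariantly diffeomorphic, by maps that are linear on slices. The equivariant linear isometries of the disk bundle $T\times_{C_e}D^4$ form the connected group $(T\times U(2))/C_e$. Hence these maps extend over the edge tubes to an equivariant diffeomorphism $\Phi:U\to U'$.

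The quotient $Q=U/T$ is homeomorphic to a $4$-dimensional $1$-handlebody with spine $\cG$. Its exterior $Y=X\setminus\operatorname{int}Q$ is a smooth, simply connected manifold. The group $H_2(Y)$ is generated by linking spheres in $\partial Y$, so $Y$ has a unique spin structure. The same holds for $Q'$ and $Y'$. The induced homeomorphism $\bar\Phi:Q\to Q'$ is a diffeomorphism on the boundary. It preserves orientation, because it preserves the non-zero labels $\beta[S_e]$.

We may change $\Phi$ on an edge tube by a loop that generates $\pi_1(U(2))$. This rotates the corresponding handle $D^3\times[0,1]$ of $Q$ by the essential loop in $SO(3)$. Such twists act transitively on the spin structures of $\partial Q$. We may therefore assume that $\bar\Phi$ matches the spin structures induced by $Y$ and $Y'$.

Homeomorphisms of $3$-manifolds are isotopic to diffeomorphisms, so $Q$ has the structure of a smooth $1$-handlebody that extends the given smooth structure on $\partial Q$. Transfer it to $Q'$ by $\bar\Phi$. We obtain smooth, orientation-preserving embeddings of $Q$ in the smooth homotopy spheres $X$ and $X'$, and they induce the same spin structure on $Q$. In a simply connected spin $4$-manifold, such an embedding is determined up to isotopy by the induced spin structure: homotopic arcs are isotopic, and the spin structure fixes their framings. Moreover, every spin structure on $Q$ is induced by an embedding in a ball. Hence
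$$Y\cong Y_0\,\#\,X\qquad\text{and}\qquad Y'\cong Y_0\,\#\,X',$$
compatibly with $\bar\Phi$ on the boundary, where $Y_0$ is the exterior of an embedding of $Q$ in $S^4$.

Every smooth homotopy $4$-sphere is homeomorphic to $S^4$ \cite{Fr} and smoothly $h$-cobordant to $S^4$ \cite{KM}. So $\bar\Phi|_{\partial Y}$ extends to a homeomorphism $Y\to Y'$. There is also a smooth $h$-cobordism $Z$ from $Y$ to $Y'$ that is a product along the boundary, via $\bar\Phi$.

The principal $T$-bundles over $Y$ and $Y'$ are classified by the labels. Hence the homeomorphism lifts to an isomorphism between them, and they extend to a common bundle over $Z$. In either case, the resulting identification over $\partial Y$ differs from $\Phi$ by a map $\partial Y\to T$. Since $H^1(Q)\to H^1(\partial Q)$ is onto, this map is homotopic to the restriction of a map $\tau:Q\to T$ that is constant on the vertex tubes and a smooth function of the coordinate in $[0,1]$ on each edge tube. Replacing $\Phi$ by $\tau\cdot\Phi$ and adjusting on a collar removes the discrepancy.

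In the first case, gluing gives an equivariant homeomorphism $M\to M'$. In the second, gluing $U\times[0,1]$ to the bundle over $Z$ gives a smooth $h$-cobordism from $M$ to $M'$. The $h$-cobordism theorem now provides a diffeomorphism.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{D}}]
By Lemma \ref{reduction}, we may assume that the action is trivalent, and we use the notation of Section \ref{s2.2}. Since $k=3$ and $\rho(M)=1$, Theorem \ref{B} applies with $r=1$ and with $r=2$.

By Lemma \ref{support}, a class in the kernel of $\delta$ vanishes on every orbit. Theorem \ref{B} with $r=1$ and \eqref{cohom} then give $H^2(X;\qqq)=0$. As $X$ is a closed, simply connected $4$-manifold, it is a homotopy sphere. Thus $\delta$ is an isomorphism, and $b_1(\cG)=3+b_2(M)\geq3$ by \eqref{H2}.

Two disjoint circuits in $\cG$ would correspond under $\delta$ to two linearly independent classes. By Lemma \ref{support}, at least one of them would vanish on any given orbit. This contradicts Theorem \ref{B} with $r=2$. By Lemma \ref{graph}, $\cG$ is $K_4$ or $K_{3,3}$.

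Let $P$ be $S^7$ in the first case and $SU(3)$ in the second, with the action of the torus $\widehat T$ from Example \ref{models}. Identify the graph of $P$ with $\cG$. By \eqref{beta} and \eqref{hom}, we obtain a surjection
$$\pi_1(\widehat T)\cong H^1(\cG)\cong H_2(X_0)\xrightarrow{\ \beta\ }\pi_1(T)$$
that takes the labels of $P$ to those of $M$. It is induced by an epimorphism $\widehat T\to T$ with connected kernel $\Gamma$, which is trivial in the first case and a circle in the second. Two labels at a vertex form a basis of the fundamental group of the isotropy group, both in $P$ and in $M$. Hence each isotropy group of $P$ maps isomorphically onto the corresponding isotropy group of $M$, and so $\Gamma$ acts freely on $P$.

The quotient $M'=P/\Gamma$ is therefore $S^7$ or an Eschenburg space. It carries a trivalent $T$-action whose orbit space is a homotopy sphere and whose labeled graph is that of $M$. Proposition \ref{rigidity} completes the proof.
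\end{proof}

\end{document}
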